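\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbP}{\mathbb P}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\St}{{\rm St}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\title{Quasisimple K\"ahler and projective groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We construct a smooth complex projective surface whose fundamental group is infinite and simple modulo its centre. Thus there is an infinite K\"ahler group in which every proper normal subgroup is central. The group is a central quotient of a Steinberg group over a simple ring. It arises from a general procedure which turns certain quotients of group rings of projective groups into new projective groups.
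\end{abstract}

\section{Introduction}
Which groups occur as fundamental groups of compact K\"ahler manifolds, or of smooth complex projective varieties? Such groups are known as K\"ahler groups and projective groups, respectively. Their study begins with a result of Serre \cite{Serre}:

\begin{theorem*}
All finite groups are projective.
\end{theorem*}

Baues and Riesterer \cite{BR} took the next step. They determined the virtually abelian K\"ahler groups and showed that these are projective. Jiang and Li \cite{JL} have recently announced that the two classes agree in general.

Serre's theorem covers the finite simple groups, but no infinite simple K\"ahler group is known. Thompson's groups $T$ and $V$ and the Burger--Mozes groups have been tested, and they are not K\"ahler \cite{NR,Delcroix}. In the other direction, Toledo \cite{Toledo} found projective groups which are not residually finite, and Hu and Wu \cite{HW} have just constructed infinite projective groups without non-trivial finite quotients. This paper is concerned with the question behind these results: \emph{How few normal subgroups can an infinite K\"ahler group have?}

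\subsection{Quasisimple projective groups}
A group is \emph{quasisimple} if it is perfect and its quotient by the centre is simple.

\begin{theorem}\label{thm:main}
There is a smooth complex projective surface whose fundamental group $G$ is quasisimple, with $G/Z(G)$ infinite. Every proper normal subgroup of $G$ is central.
\end{theorem}

\begin{corollary}\label{cor:main}
The group $G$ has Kazhdan's property (T) and contains every finite group. Every non-trivial quotient of $G$ maps onto the infinite simple group $G/Z(G)$. In particular, $G$ has no non-trivial linear representation of finite dimension over any field.
\end{corollary}

Theorem \ref{thm:main} settles the existence of infinite simple K\"ahler groups \emph{up to a central extension}. We do not determine $Z(G)$, and we do not expect it to be trivial. Whether there is an example with trivial centre remains open.

\subsection{Steinberg groups as projective groups}
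Let $U$ be a smooth connected quasi-projective variety. A \emph{boundary loop} is an element of $\pi_1(U)$ which is freely homotopic to the boundary of a punctured holomorphic disc in $U$, where the disc is meromorphic at the puncture. We call a quotient $\pi$ of $\pi_1(U)$ a \emph{filling} of $U$ if the kernel is generated by boundary loops and every boundary loop has finite order in $\pi$. The images of boundary loops in $\pi$ are its \emph{inertia elements}. For an element $g$ of order $m$ put $\nu(g)=1+g+\dots+g^{m-1}$.

The Steinberg group $\St_N(R)$ of a ring $R$, $N\geq3$, has generators $x_{ab}(r)$, where $r\in R$ and $1\le a\neq b\le N$. They are additive in $r$ and satisfy
$$[x_{ab}(r),x_{bc}(s)]=x_{ac}(rs)\quad(a\neq c),\qquad [x_{ab}(r),x_{cd}(s)]=1\quad(b\neq c,\ a\neq d).$$
Here $[x,y]=xyx^{-1}y^{-1}$. Elementary matrices define a homomorphism $\St_N(R)\to\GL_N(R)$. Our main construction is the following.

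\begin{theorem}\label{thm:machine}
Let $\pi$ be a filling with finite abelianisation, let $g_1,\dots,g_r$ be inertia elements, and put
$$R=\bbF_3[\pi]\big/\big(\nu(g_1),\dots,\nu(g_r)\big).$$
Assume that $R=R_+\times R_-$ is a product of two non-zero rings which are interchanged by the anti-involution induced by $\gamma\mapsto\gamma^{-1}$. Then there are $N\geq3$, a smooth projective surface with fundamental group $G$, and a surjection $\St_N(R_+)\to G$ whose kernel maps into $\{\pm1\}\subset\GL_N(R_+)$.
\end{theorem}

\subsubsection{Simple rings from virtually abelian groups}
Let a group $\Gamma$ act on a compact totally disconnected space $\Omega\ne\emptyset$, and let $C(\Omega,k)$ be the ring of locally constant functions with values in a field $k$. A \emph{crossed product} is a ring $\bigoplus_{\gamma\in\Gamma}C(\Omega,k)u_\gamma$, where $u_1=1$, each $u_\gamma$ is a unit which induces the action of $\gamma$ by conjugation, and $u_\gamma u_{\gamma'}\in C(\Omega,k)u_{\gamma\gamma'}$.

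\begin{theorem}\label{thm:ring}
The data in Theorem \ref{thm:machine} can be chosen so that $R_+$ is a crossed product over a finite field, for a free and minimal action of an infinite virtually abelian group.
\end{theorem}

\begin{theorem}\label{thm:normal}
Let $R$ be a crossed product over a finite field $k$, for a free and minimal action of an infinite group. For $N\geq3$, every proper normal subgroup of $\St_N(R)$ is central.
\end{theorem}

\subsection{Notes}
Producing projective groups by killing powers of meridians is a well known device, see \cite{BK,HW,OAI}. Proposition \ref{prop:surface} is a variant of it, based on Kawamata's covering trick \cite{Kawamata}. The surface of \cite{OAI} is also built from divisors on a product of elliptic curves, but there one only exhibits an infinite quotient of the fundamental group. For Theorem \ref{thm:main} we have to control all of its relations.

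This control comes from the description of $\Sp_{2m}(\bbF_3)$ as a quotient of a braid group, due to Assion \cite{Assion} and Wajnryb \cite{Wajnryb}, which we extend from the disc to surfaces. The manipulation of transvections in \S\ref{sect:steinberg} is in the spirit of van der Kallen \cite{vdK2}.

The dynamical system in Theorem \ref{thm:ring} is of Toeplitz type. Forcing a hierarchy by local rules goes back to Robinson \cite{Robinson}. The idea of doing so with leading $p$-adic digits along lines of several directions is taken from Greenfeld and Tao \cite{GT}. Deducing infinitely many commutation relations from transversal ones is Baumslag's trick \cite{Baumslag}. The proof of Theorem \ref{thm:normal} is a localisation argument of the kind used for topological full groups \cite{Matui}.

\subsection{Structure of the paper}
Section \ref{sect:fillings} realises fillings by surfaces and Lefschetz pencils. Theorem \ref{thm:ring} is proved in section \ref{sect:rules}. Section \ref{sect:braids} derives the Steinberg relations in a quotient of a surface braid group, and section \ref{sect:construction} uses them to prove Theorem \ref{thm:machine}. Section \ref{sect:normal} contains the proofs of Theorem \ref{thm:normal}, Theorem \ref{thm:main} and Corollary \ref{cor:main}.

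\section{Fillings and Lefschetz pencils}\label{sect:fillings}
We show here that fillings are projective, and that prescribed inertia elements can be made into vanishing cycles. We use the Lefschetz theorem for smooth quasi-projective varieties \cite{GM}: a general hyperplane section induces a surjection on $\pi_1$ if it is a curve, and an isomorphism if it has larger dimension.

\begin{proposition}\label{prop:surface}
Let $\pi$ be a filling and let $g_1,\dots,g_r$ be non-trivial inertia elements, $r\geq0$. There is a normal projective surface $Y$ with $\pi_1(Y_{\rm reg})\cong\pi$, all of whose singular points have the form $xy=t^m$. Their local fundamental groups inject into $\pi$, and up to conjugacy they are exactly the groups $\la g_i\ra$. In particular, taking $r=0$, the group $\pi$ is the fundamental group of a smooth projective surface.
\end{proposition}

\begin{proof}
A normal crossing compactification of $U$ shows that, up to conjugacy, the boundary loops lie in finitely many finitely generated abelian groups. So finitely many non-trivial boundary loops normally generate the kernel of $\pi_1(U)\to\pi$. Choose discs for these loops and for the $g_i$. Replacing $U$ by $U\times\bbC^2$ and a disc $\varphi$ by $z\mapsto(\varphi(z),z,0)$, we may assume that the discs are immersed at their centres. After blowing up boundary points, they meet the boundary transversally at smooth points.

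Now take a general surface section. We obtain a smooth projective surface $X$ and a simple normal crossing divisor $D=\sum D_j$, with meridians $\mu_j$, such that
$$\pi=\pi_1(X\setminus D)/\nc{\mu_j^{m_j}},$$
where $m_j$ is the order of $\mu_j$ in $\pi$. Each $g_i$ is conjugate to some $\mu_j$. Choose one such $j$ for each $i$ and call it \emph{marked}.

To each $j$ attach general very ample curves $F$ such that $D_j+F$ is divisible by $m_F:=m_j$ in ${\rm Pic}(X)$. Use one curve if $j$ is marked, and two otherwise. Let $X^\circ$ be the complement of $D$ and of all these curves. The meridian $\phi_F$ of $F$ is central in $\pi_1(X^\circ)$. Indeed, it is central in the fundamental group of the part of $X^\circ$ in a tube around $F$. This group maps onto $\pi_1(X^\circ)$, because the tube contains a general member of $|F|$.

Put $\pi'=\pi_1(X^\circ)/\nc{\mu_j^{m_j},\phi_F^{m_F}}$. The cyclic covers branched along the divisors $D_j+F$ define a homomorphism $\chi:\pi'\to\prod_F\bbZ/m_F$, which maps the $\phi_F$ to the standard generators. Hence $\pi'=\ker\chi\times\prod_F\la\phi_F\ra$ and $\ker\chi\cong\pi$.

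Let $Y\to X$ be the normal branched cover defined by $\chi$. The local group at a branch point is a product of at most two of the cyclic groups $\bbZ/m_j$, $\bbZ/m_F$. It injects under $\chi$, except at the points of $D_j\cap F$ with $j$ marked and $F$ attached to $j$. Over these points $Y$ has the form $xy=t^{m_j}$, with local group generated by $\mu_j\phi_F^{-1}$. Elsewhere $Y$ is smooth and is an orbifold covering of $X$. Therefore $\pi_1(Y_{\rm reg})=\ker\chi$.
\end{proof}

\paragraph{The pencil}
Take a general pencil of hypersurface sections of $Y$ of large degree, and blow up its base points. This gives a family of irreducible curves $\Sigma_t$, $t\in\bbP^1$, with at least two disjoint sections $s,s'$ coming from base points. The smooth fibres have genus at least two, and each singular fibre has a single node. Let $\Sigma$ be a smooth fibre and put $S=\Sigma\setminus s$.

The vanishing cycles $\delta_i\subset S$ are non-separating. The local monodromy is a power $T_{\delta_i}^{m_i}$ of a Dehn twist, and there are two cases.
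\begin{enumerate}
\item The node is a smooth point of $Y$. Then $m_i=1$, and we call $\delta_i$ \emph{ordinary}.
\item The node is a singular point $xy=t^{m_i}$ of $Y$. Then $\delta_i$ generates its local group, and we call $\delta_i$ \emph{special}.
\end{enumerate}

\begin{lemma}\label{lem:pencil}
We have $\pi=\pi_1(S)/\nc{\delta_i^{m_i}}$. The ring $R$ of Theorem \ref{thm:machine} is the quotient of $\bbF_3[\pi_1(S)]$ by the ideal generated by the elements $1-\delta_i$, for ordinary $\delta_i$, and $1+\delta_i+\dots+\delta_i^{m_i-1}$, for special $\delta_i$.
\end{lemma}

\begin{proof}
The total space, with $s$ and the singular points of $Y$ removed, has fundamental group $\pi$. Over the regular values, the section $s'$ splits the homotopy sequence. Adding the singular fibres kills the meridians along $s'$. So $\pi$ is the quotient of $\pi_1(S)$ by the relations $\gamma=T_{\delta_i}^{m_i}(\gamma)$. As $\delta_i$ is non-separating, these are equivalent to $\delta_i^{m_i}=1$. The second claim follows, since $\delta^m-1=(\delta-1)(1+\dots+\delta^{m-1})$.
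\end{proof}

\section{Local rules on an elliptic arrangement}\label{sect:rules}
This section proves Theorem \ref{thm:ring}. The eigenvalues of meridians will label the hyperplanes of a periodic arrangement, and the relations $\nu(g_i)=0$ will restrict the labels of hyperplanes which meet. We choose these restrictions so that they force all meridians to commute and leave only a minimal set of labellings.

\subsection{The arrangement}
Put $\Lambda=\bbZ+\bbZ\sqrt{-1}$ and fix a prime $p>13^4$. Write $\Lambda_p=\Lambda\otimes\bbZ_p$ and $\bar\Lambda=\Lambda/p\Lambda$. In this section a bar denotes reduction modulo $p$. For $1\le t\le13$ and $1\le i\le4$ define linear forms on $\bbC^5$ by
$$L_t(u)=u_0+tu_1+t^2u_2+t^3u_3+t^4u_4,\qquad L_{t,i}(u)=L_t(u)+pu_i.$$
We call the $52$ pairs $\alpha=(t,i)$ \emph{directions}. The following properties hold.
\begin{enumerate}
\item[(L1)] Any three of the $L_\alpha$ are linearly independent.
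\item[(L2)] A non-zero vector in $\bar\Lambda^5$ is annihilated by at most four of the $L_t$.
\item[(L3)] For each $t$, the map $(L_t,u_1,\dots,u_4)$ is an automorphism of $\Lambda^5$.
\end{enumerate}
Here (L3) is clear and (L2) is Vandermonde's determinant. For (L1) we need that no three of the points $(t,t^2,t^3,t^4)+pe_i$ are collinear. For three different values of $t$ this holds modulo $p$, and for a single value of $t$ it is clear. In the remaining case, two of the points have a common coordinate, and the third differs from them in all coordinates.

Let $\cA$ be the arrangement of the hyperplanes $H_{\alpha,x}=\{L_\alpha=x\}$, $x\in\Lambda$. A \emph{flat} is a non-empty intersection of hyperplanes of $\cA$. Put $K=\pi_1(\bbC^5\setminus\bigcup\cA)$. A \emph{meridian} of $H$ is any element of $K$ in the conjugacy class of a small loop around $H$. Let $K_\alpha$ be generated by all meridians of direction $\alpha$. The groups $K_\alpha$ are normal and generate $K$.

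\begin{lemma}\label{lem:commute}
For $\alpha\neq\beta$, the groups $K_\alpha$ and $K_\beta$ commute.
\end{lemma}

\begin{proof}
Choose a rational vector $d$ which is annihilated by $L_\alpha$ and by no other $L_\beta$. Call a line parallel to $d$ \emph{good} if the hyperplanes of the directions $\beta\ne\alpha$ meet it in distinct points. The other lines form a periodic arrangement in $\bbC^5/\bbC d$. By (L1), no hyperplane of that arrangement is parallel to $\ker L_\alpha$.

The complement of $\cA$ is a fibre bundle over the set of good lines which lie in no hyperplane of direction $\alpha$. The fundamental group of this bundle maps onto $K$. Hence the image $K'$ of the fundamental group of a fibre is normal in $K$, and it contains $K_\beta$ for all $\beta\neq\alpha$. Any $H$ of direction $\alpha$ contains a good line. Moving this line around $H$, we see that one meridian of $H$ commutes with $K'$. Since $K'$ is normal, they all do.
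\end{proof}

Let $\Gamma$ be generated by the translations in $2p\Lambda^5$ and the involution $u\mapsto(p,0,0,0,0)-u$. This is a virtually abelian group with finite abelianisation, and it preserves $\cA$. Write ${\rm sgn}(\gamma)=\pm1$ for the linear part of $\gamma$. Since $p$ is odd, an element with ${\rm sgn}(\gamma)=-1$ preserves no hyperplane of $\cA$, and its fixed point lies on none of them.

\subsection{Labellings}
Put $V=(\bar\Lambda\setminus0)\times\{\pm1\}$ and $-(v,\epsilon)=(-v,-\epsilon)$. The group $\Gamma$ acts on the compact space $V^\cA$ of \emph{labellings} by $(\gamma f)(\gamma H)={\rm sgn}(\gamma)f(H)$. For $x\in\Lambda_p\setminus0$ let $\varphi(x)\in\bar\Lambda\setminus0$ be its leading digit: if $x=p^jx'$ with $x'\notin p\Lambda_p$, then $\varphi(x)=\bar x'$.

Call $c\in p\Lambda_p^5$ \emph{generic} if $L_\alpha(c)\notin\Lambda$ for all $\alpha$. Generic points are dense. For generic $c$ and $\epsilon=\pm1$ define a labelling by
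\begin{equation}\label{eq:label}
f_{c,\epsilon}(H_{\alpha,x})=\big(\varphi(x-L_\alpha(c)),\,\epsilon\big).
\end{equation}
Let $\Omega$ be the closure of the set of these labellings. It is invariant under $\Gamma$.

\begin{lemma}\label{lem:minimal}
The action of $\Gamma$ on $\Omega$ is free and minimal.
\end{lemma}

\begin{proof}
By compactness, every $f\in\Omega$ has a sign $\epsilon$ and a \emph{centre} $c\in p\Lambda_p^5$ such that $f$ is given by \eqref{eq:label} whenever $x\neq L_\alpha(c)$. The centre is unique, because $L_\alpha(c)$ is the only point of $\Lambda_p$ near which $x\mapsto f(H_{\alpha,x})$ takes more than one value infinitely often. Non-trivial translations move the centre, and the other non-trivial elements change the sign. So the action is free. The orbit of $f$ contains labellings of either sign with centres arbitrarily close to a given generic point $c'$. Its closure therefore contains all $f_{c',\epsilon}$.
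\end{proof}

A labelling of the finitely many hyperplanes which contain a given flat is \emph{admissible} if it extends to an element of $\Omega$. We note three consequences of admissibility.
\begin{enumerate}
\item[(A1)] If $x\notin p\Lambda$, the first component of the label of $H_{\alpha,x}$ is $\bar x$.
\item[(A2)] The labels of two hyperplanes which meet have the same sign.
\item[(A3)] At a point $u\in\Lambda^5$ there is $v\in\Lambda_p^5$, with $\bar v\neq0$, such that the first component of the label in direction $\alpha$ is $\varphi(L_\alpha(v))$, for all $\alpha$.
\end{enumerate}

\subsection{The ring}
Number the directions from $0$ to $51$, and put $b=|V|+1$. For each $H$ of direction $\alpha$ choose a bijection $\kappa_H:V\to\{b^\alpha,2b^\alpha,\dots,|V|b^\alpha\}$, such that $\kappa_{\gamma H}({\rm sgn}(\gamma)v)=\kappa_H(v)$. This is possible because the stabiliser of $H$ consists of translations. Let $q>b^{52}$ be a power of $23$. A labelling $f$ of the hyperplanes through a flat is then determined by the residue of $\sum_H\kappa_H(f(H))$ modulo $q$.

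Let $U_0$ be the quotient by $\Gamma$ of the complement of $\cA$ and of the fixed points of $\Gamma$. Put $U=U_0\times\bbC^*$, and let $\zeta$ generate $\pi_1(\bbC^*)$. Define $\pi$ as the quotient of $\pi_1(U)$ by $\zeta^q$ and the $q$-th powers of all meridians. Up to a power of $\zeta$, a boundary loop of $U$ is conjugate either to a product of powers of commuting meridians, or to an element of order two. So $\pi$ is a filling. It is an extension of $\Gamma$ by a group generated by torsion elements, and hence has finite abelianisation.

For a flat $F$, let $z_F$ be the boundary of a small general disc through a general point of $F$. It is a product of meridians, one for each hyperplane containing $F$. As the inertia elements $g_i$ we take
\begin{enumerate}
\item the element $\zeta^{q/23}$;
\item the elements $z_F\zeta^{-j}$, where $F$ represents one of the finitely many $\Gamma$-orbits of flats, and $j\in\bbZ/q$ is not the sum belonging to an admissible labelling at $F$.
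\end{enumerate}

The first relation says that $\zeta$ is a root of the $q$-th cyclotomic polynomial. We have $3^{11}\equiv1$ modulo $23$, but not modulo $23^2$. So $3$ generates the subgroup of index two in $(\bbZ/q)^\times$, and this subgroup does not contain $-1$. The cyclotomic polynomial therefore has two irreducible factors over $\bbF_3$, which are interchanged by $\zeta\mapsto\zeta^{-1}$. Accordingly $R=R_+\times R_-$, and $R_+$ is an algebra over a finite field $k=\bbF_3(\zeta)$.

In $R_+$, an element of order dividing $q$ is a linear combination of its spectral idempotents. The second set of relations says that $\zeta^j$ is not an eigenvalue of $z_F$. In particular, the eigenvalues of a meridian of $H$ have the form $\zeta^{\kappa_H(v)}$, and we call $v$ the corresponding \emph{value} of the meridian.

Choose arbitrary meridians of the hyperplanes through a flat $F$, one for each. By Lemma \ref{lem:commute} they commute and their product is conjugate to $z_F$. So the joint spectral idempotent of every inadmissible tuple of values is zero.

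Let $\mathfrak A\subset R_+$ be the subalgebra generated by $K$, and let $E$ be a central idempotent of $\mathfrak A$. We say that a statement about the values of commuting meridians holds \emph{on $E$} if $E$ annihilates the joint spectral idempotents of all tuples which violate it. By (A2), all meridians have the same sign. In the next lemma, `value' refers to the first component.

\begin{lemma}\label{lem:hierarchy}
For each $j\geq1$ there is a partition of $1$ into orthogonal central idempotents $E_c$ of $\mathfrak A$, indexed by $c\in p\Lambda^5/p^j\Lambda^5$, with the following property. On $E_c$, every meridian of $H_{\alpha,x}$ with $x\not\equiv L_\alpha(c)$ modulo $p^j$ has the value $\varphi(x-L_\alpha(c))$. The partition for $j+1$ refines the partition for $j$, compatibly with the indices.
\end{lemma}

\begin{proof}
For $j=1$ this is (A1). Assume it for $j$, choose a representative $c\in p\Lambda^5$, and work on $E_c$.

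\emph{Step 1.} Fix $t$. Let $y_1,\dots,y_4\in\Lambda$ have distinct residues. Let $\mu_i$ be a meridian of the hyperplane $L_{t,i}=L_{t,i}(c)+p^jy_i$, with value $v_i$. We claim that there is $a\in\bar\Lambda$ such that
\begin{equation}\label{eq:majority}
\bar y_i-v_i=a\quad\text{for all $i$ with }\bar y_i\neq a .
\end{equation}
By (L3) there is $y\in\Lambda^5$ with $L_t(y)=0$ and with last coordinates $y_1,\dots,y_4$. The four hyperplanes pass through $u=c+p^{j-1}y$. Complete the $\mu_i$ to a set of meridians at $u$, and let $v$ be as in (A3). By induction, the value in direction $(t',i)$ is $L_{t'}(\bar y)$ whenever this is non-zero. It is also $L_{t'}(\bar v)$ whenever that is non-zero. By (L2), the forms $L_{t'}$ agree on $\bar y$ and $\bar v$ for at least $13-8=5$ indices $t'$, and so $\bar v=\bar y$. Thus $L_t(v)=-pa'$ for some $a'\in\Lambda_p$, and $L_{t,i}(v)/p\equiv y_i-a'$ modulo $p$. This proves \eqref{eq:majority}, with $a=\bar a'$.

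At most one index is exceptional in \eqref{eq:majority}. So $a$ is the majority among \emph{any three} of the differences $\bar y_i-v_i$. The idempotent $E_{t,a}\le E_c$ on which this majority equals $a$ can therefore be written without any given $\mu_i$. This has two consequences. First, $E_{t,a}$ does not change if we replace one pair $(y_i,\mu_i)$, so it is independent of all choices. Second, by Lemma \ref{lem:commute} it commutes with every $K_\alpha$, so it is central. On $E_{t,a}$, every meridian of $L_{t,i}=L_{t,i}(c)+p^jy_i$ with $\bar y_i\neq a$ has the value $\bar y_i-a$.

\emph{Step 2.} Suppose that $\prod_tE_{t,a_t}\neq0$. It remains to find $c'\in\bar\Lambda^5$ with $L_t(c')=a_t$ for all $t$, since we may then give this product the index $c+p^jc'$.

Choose $y\in\Lambda^5$ with $L_t(\bar y)\neq a_t$ for all $t$. At the point $c+p^jy$ the values are $L_t(\bar y)-a_t$. With $v$ as in (A3), the vector $c'=\bar y-\bar v$ satisfies $L_t(c')=a_t$ whenever $L_t(\bar v)\neq0$, hence for at least nine $t$. By (L2) there is only one such $c'$, so it does not depend on $y$. Since $p^2>26$, we may choose $y$ so that also $L_t(\bar y-c')\neq0$ for all $t$. Then no $L_t(\bar v)$ vanishes, and we are done.
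\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ring}]
Consider meridians of $H_{\alpha,x}$ and $H_{\alpha,x'}$, where $x\neq x'$. Take $j$ so large that $x\not\equiv x'$ modulo $p^j$. On each $E_c$, and for each common sign, one of the two meridians is a scalar. So they commute in $R_+$. Together with Lemma \ref{lem:commute}, this shows that a meridian $\mu$ of $H$ commutes in $R_+$ with all meridians of all other hyperplanes. These generate $K$ together with $\mu$, because $\pi_1(\bbC^5\setminus H)=\bbZ$. Hence $\mathfrak A$ is commutative.

The abelianisation of $K$ is free on the hyperplanes. It follows that $R_+$ is a crossed product of $C(\Omega',k)$ by $\Gamma$, where $\Omega'\supset\Omega$ is the set of labellings which are admissible at every flat. In view of Lemma \ref{lem:minimal}, it remains to show that $\Omega'=\Omega$.

Let $f\in\Omega'$. By Lemma \ref{lem:hierarchy} there are $c\in p\Lambda_p^5$ and $\epsilon$ such that $f$ is given by \eqref{eq:label}, except on the finitely many hyperplanes $H_{\alpha,x}$ with $x=L_\alpha(c)$. Their equations have a $p$-adic solution, hence a rational one, so they have a common flat. By admissibility, $f$ agrees on them with some $f_{c',\epsilon}$. Put $c_j=c+p^j(c'-c)$. On the exceptional hyperplanes,
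$$x-L_\alpha(c_j)=p^j\big(x-L_\alpha(c')\big).$$
So $f$ is the limit of labellings $f_{\tilde c_j,\epsilon}$, where $\tilde c_j$ is a generic point sufficiently close to $c_j$.
\end{proof}

\section{Surface braid groups and Steinberg relations}\label{sect:braids}
This section is purely topological. Let $\Sigma$ be a closed oriented surface of positive genus, and let $S=\Sigma\setminus s$ be the complement of a point. Put $\Pi=\pi_1(S)$ and $A=\bbF_3[\Pi]$. From now on a bar on a ring element denotes the anti-involution $\gamma\mapsto\gamma^{-1}$. We refer to \cite{FM} for Dehn twists and point pushing.

\subsection{The homology representation}
Let $P\subset S$ be a set of $n$ points, where $n\geq7$ is odd. Let $B$ be the braid group on these points, viewed as a group of mapping classes of $(S,P)$. An \emph{arc} is an embedded arc which joins two different points of $P$ and avoids the others. The half twists $\sigma_a$ along arcs generate a normal subgroup $B^0$, and $B/B^0=H_1(S,\bbZ)$.

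Fix a character $\varepsilon:H_1(S\setminus P)\to\{\pm1\}$ which is $-1$ on the small loops around the points of $P$. Its stabiliser $B^\varepsilon$ has finite index in $B$ and contains $B^0$. The character defines a branched double cover of $S$. Let $\hat S$ be its pull-back to the universal cover $\tilde S$. Let $M$ be the $(-1)$-eigenspace of the covering involution on $H_1(\hat S,\bbF_3)$. This is a right $A$-module, with the skew-hermitian intersection form
$$\la x,y\ra=\sum_{\gamma\in\Pi}(x\gamma\cdot y)\,\gamma,\qquad\la xr,yr'\ra=\bar r\la x,y\ra r'.$$
The group $B^\varepsilon$ acts on $M$ by a representation $\rho$ which preserves this form.

A lift of an arc $a$ to $\tilde S$ is covered by a simple closed curve in $\hat S$. We denote its class in $M$, which is defined up to sign, by the same letter. With the appropriate orientation convention, $\rho(\sigma_a)$ is the transvection $\tau_a(x)=x+a\la a,x\ra$. If $u$ and $v$ are isotropic and orthogonal, put
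$$E(u,v)\,x=x+u\la v,x\ra+v\la u,x\ra .$$
Then $E(u,vr)=E(v,u\bar r)$, and $E(u,v)E(u,v')=E(u,v+v')$ if also $\la v,v'\ra=0$.

\paragraph{The relations of Assion}
Let $\bar B$ be the quotient of $B$ by the cubes of all half twists and the squares of the Dehn twists about all discs which contain exactly five points of $P$. These elements lie in $B^0$ and act trivially on $M$. Let $\bar B^0$ be the image of $B^0$.

Call a disc $D\subset S$ \emph{full} if it contains $P$ in its interior. The arcs in one lift of $D$ span a symplectic $\bbF_3$-space $\Phi_D$ of dimension $n-1$. Let $F_D\subset\bar B^0$ be the image of the braid group of $D$. We use the following theorem \cite{Assion,Wajnryb}: for odd $n\geq5$, the homology representation of the braid group $B_n$ of the disc induces an isomorphism
$$B_n\big/\nc{\sigma_1^3,(\sigma_1\sigma_2\sigma_3\sigma_4)^{10}}\cong\Sp_{n-1}(\bbF_3).$$
(By \cite{Wajnryb} the kernel is normally generated by elements of $B_5$. By \cite{Coxeter} the group $B_5/\nc{\sigma_1^3}$ has order $3\,|\Sp_4(\bbF_3)|$, and the second relator generates the extra factor.) Hence
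\begin{equation}\label{eq:assion}
\rho\text{ is injective on $F_D$, and identifies it with }\Sp(\Phi_D).
\end{equation}

\subsection{Tethers}
Let $a$ and $b$ be disjoint arcs. A \emph{tether} is an embedded path $\eta$ from the middle of $a$ to the middle of $b$, which is otherwise disjoint from $a\cup b\cup P$. Let $T$ be the Dehn twist about a regular neighbourhood of $a\cup\eta\cup b$, and put $\theta_\eta=T\sigma_a^{-2}\sigma_b^{-2}$. This braid pushes $b$ once around $a$. Equally, it pushes $a$ once around $b$.

For lifts joined by a lift of $\eta$, and suitable signs, $\rho(T)=\tau_{a+b}^2$. So $\rho(\theta_\eta)=E(a,b)^2$. Let $C(a,b,\eta)\subset\bar B^0$ be the subgroup generated by $\theta_\eta$. By \eqref{eq:assion} it has order three.

\begin{lemma}\label{lem:tether}
The group $C(a,b,\eta)$ depends only on the homotopy class of $\eta$ in $S$.
\end{lemma}

\begin{proof}
Let $Q(a,b)$ be the group of braids of the remaining $n-4$ points in $S\setminus(a\cup b)$. We first show:
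\begin{equation}\label{eq:Q}
Q(a,b)\text{ normalises }C(a,b,\eta)\text{, for every }\eta .
\end{equation}
Choose a full disc $D$ containing $a\cup\eta\cup b$. Then $Q(a,b)$ is generated by braids in $D$ and by pushes along loops which avoid $a\cup\eta\cup b$. The latter commute with $\theta_\eta$. The former fix the classes $a$ and $b$ up to sign, so they normalise $C(a,b,\eta)$ by \eqref{eq:assion}.

The stabiliser of $a$ and $b$ in $B$ acts transitively on the tethers. The tracks of $a$ and $b$ map it to $\Pi\times\Pi$. Let $Q_0$ be the kernel. Pushing a neighbourhood of $a\cup\eta\cup b$ fixes $\eta$ and realises the whole diagonal of $\Pi\times\Pi$. Therefore homotopic tethers lie in one orbit of $Q_0$.

By the Birman exact sequence, $Q_0$ is generated by $Q(a,b)$, $\sigma_a$, $\sigma_b$ and the braids $\theta_{\eta'}$, where $\eta'$ runs over all tethers. The half twists $\sigma_a$ and $\sigma_b$ commute with $\theta_\eta$. So it remains to prove that $\theta_{\eta'}$ normalises $C(a,b,\eta)$.

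Choose arcs $c,c^*$ which meet in one endpoint and avoid $a\cup\eta'\cup b$. By \eqref{eq:Q} we may move $\eta$ by an element of $Q(a,b)$, so that it also avoids $c\cup c^*$. Take a full disc containing $a\cup\eta\cup b$ and $c\cup c^*$, and take tethers $\eta_1$ from $a$ to $c$ and $\eta_2$ from $c^*$ to $b$ inside it. By \eqref{eq:assion}, the commutator of any two generators of $C(a,c,\eta_1)$ and $C(c^*,b,\eta_2)$ generates $C(a,b,\eta)$. Now $\theta_{\eta'}$ lies in $Q(a,c)$, because it pushes $b$ around $a$. It lies in $Q(c^*,b)$, because it pushes $a$ around $b$. By \eqref{eq:Q} it normalises both groups, and hence also $C(a,b,\eta)$.
\end{proof}

Every homotopy class is represented by a tether. So, if $u,v\in M$ are classes of lifts of two disjoint arcs, the lemma gives a well defined element
$$X(u,v)\in\bar B^0,\qquad\rho(X(u,v))=E(u,v),$$
which lies in the group $C$ of any tether that lifts to a path between the two lifts. We have $X(u,v)=X(v,u)=X(u\gamma,v\gamma)$ and $X(u,-v)=X(u,v)^{-1}$. We put $X(u,0)=1$.

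\paragraph{The disc principle}
Suppose we are given pairwise disjoint trees in $S$, each a union of arcs, together with one lift of each tree. Then some full disc $D$ has a lift which contains all these lifts. (Take any full disc containing the trees, and push each tree along a suitable loop.) By Lemma \ref{lem:tether}, all elements $X(u,v)$ formed from arcs of the lifted trees lie in $F_D$. So by \eqref{eq:assion} \emph{a relation among these elements holds as soon as it holds under $\rho$}.

\subsection{A basis of arcs}
View $S$ as the interior of a disc $D^+$ with bands attached. Choose disjoint discs $D_1,\dots,D_6\subset D^+$. In $D_j$ place three points of $P$, joined by arcs $w_j$ and $w_{-j}$ with one common endpoint. Choose a graph without loops or multiple edges onto which $S\setminus\bigcup D_j$ retracts. We take it to consist of a spine of $D^+\setminus\bigcup D_j$ and one further edge $h$ through each band. The remaining points of $P$ are its vertices. Subdividing an edge if necessary, we arrange that $n$ is odd.

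Let $\cB$ consist of the $w_{\pm j}$ and the edges of the graph. Fix lifts, with $\la w_j,w_{-j}\ra=1$, and let $H_j\subset M$ be the submodule spanned by $w_{\pm j}$. Put $\cB_j=\cB\setminus\{w_{\pm j}\}$.

The curve $\partial D_j$ encloses an odd number of points, so its preimage has no anti-invariant homology. The anti-invariant cellular chain complex of the preimage of the graph has one generator for each edge and none for the vertices. By Mayer--Vietoris, $M$ is therefore free with basis $\cB$, and $H_j^\perp$ has basis $\cB_j$. In the same way, the arcs of $\cB$ in $D^+$ give a basis of $\Phi_{D^+}$.

\begin{lemma}\label{lem:generate}
The group $\bar B^0$ is generated by the elements $X(w_{\pm1},b\gamma)$, with $b\in\cB_1$ and $\gamma\in\Pi$.
\end{lemma}

\begin{proof}
Let $B'\subset B^0$ be generated by the braids in $D^+$ and the half twists $\sigma_h$. The braids in $D^+$ and a single $\sigma_h$ generate the affine braid group of the annulus formed by $D^+$ and the band of $h$. This group is normal in the braid group of the annulus and contains all its half twists \cite{KP}. Now $B$ is generated by the braids in $D^+$ and by one push $\beta$ through each band. Such a push normalises the affine braid group of its own band. It commutes with a suitably chosen half twist through each of the other bands. So $B'$ is normal in $B$, and $B'=B^0$.

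The maps $E(w_{\pm1},b)$, for $b\in\cB_1$ in $D^+$, generate two opposite unipotent radicals of $\Sp(\Phi_{D^+})$, and these generate the whole group. Moreover, $[E(w_1,h),E(w_{-1},h)]=\tau_h^2$. The lemma follows from the disc principle.
\end{proof}

\begin{lemma}\label{lem:basic}
Let $w\in\{w_{\pm j}\}$. For $b\in\cB_j$, the elements $X(w,b\gamma)$ commute, so that they extend to an additive map $r\mapsto X(w,br)$ on $A$. Let further $w'\in\{w_{\pm l}\}$, $l\neq j$, and $b'\in\cB_j\cap\cB_l$. Then for $v=br$ and $v'=b'r'$ we have
\begin{equation}\label{eq:basic}
X(w',v')\,X(w,v)\,X(w',v')^{-1}=X(w,v)\,X(w,w'\la v',v\ra)\,X(w,v'\la w',v\ra).
\end{equation}
\end{lemma}

\begin{proof}
First let $r,r'\in\Pi$. Equation \eqref{eq:basic} holds under $\rho$, so it suffices to place its terms in one disc. If $b\not\subset D_l$, use the trees $w$, $w'$ and $b\cup b'$, where $b$ and $b'$ count as separate trees if they are disjoint. If $b\subset D_l$, use the trees $w$, $w_l\cup w_{-l}$ and $b'$. In both cases the translates $r,r'$ can be absorbed into the lifts of different trees, by means of $X(u,v)=X(u\gamma,v\gamma)$. The disc principle also shows that
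\begin{equation}\label{eq:disjoint}
X(w,b\gamma)\text{ and }X(w,b'\gamma')\text{ commute if the arcs $b,b'\in\cB_j$ are disjoint.}
\end{equation}

Given $b$, choose $l\ne j$ with $b\not\subset D_l$. By \eqref{eq:basic}, the element $X(w,b\gamma')$ is a commutator of $X(w_l,b\gamma')$ and $X(w,w_{-l})$. Both commute with $X(w,b\gamma)$, by \eqref{eq:basic} and \eqref{eq:disjoint}. This proves the first assertion.

At most one of the last two factors in \eqref{eq:basic} is non-trivial. By the cases just proved, it commutes with all $X(w,b\gamma)$ and all $X(w',b'\gamma')$. So \eqref{eq:basic} extends additively to all $r,r'\in A$.
\end{proof}

\subsection{The coefficient ring of a quotient}
Let $G$ be a quotient of $\bar B^0$, and put
$$I=\{r\in A\mid X(w_1,w_2r)=1\text{ in }G\}.$$
Let $w'^*$ denote the other arc in the disc of $w'$. By \eqref{eq:basic}, the element $X(w,b'r'r)^{\pm1}$ is a commutator of $X(w',b'r')$ and $X(w,w'^*r)$. Applying this repeatedly, we see that $I$ is a two-sided ideal, and that $X(w,br)=1$ in $G$ for all $w$, all $b$ and all $r\in I$.

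\begin{lemma}\label{lem:twist}
Let $\delta\subset S$ be a non-separating simple closed curve, let $e\geq1$ and $\epsilon=\pm1$. Assume that $T_c^e$ induces the identity on $G$, for every simple closed curve $c\subset S\setminus P$ which is isotopic to $\delta$ in $S$ and has $\varepsilon(c)=\epsilon$. Then
$$1+\epsilon\delta+\dots+(\epsilon\delta)^{e-1}\in I .$$
\end{lemma}

\begin{proof}
Choose two such curves $c,c'$ which bound an annulus that contains $w_2$, contains no other points of $P$, and avoids $w_1$. The braid $\beta=T_cT_{c'}^{-1}\in B^\varepsilon$ pushes $w_2$ once around the annulus, and $\beta^e$ induces the identity on $G$. We have $\rho(\beta)w_1=w_1$ and $\rho(\beta)w_2=\epsilon w_2\delta$, where $\delta\in\Pi$ is a suitably based and oriented representative.

Let $b$ be an arc which crosses the annulus once and avoids $w_1$ and $w_2$. Tether it to $w_1$ outside the annulus, and let $x=X(w_1,b)$. The arc $\beta(b)$ differs from $b$ only by passing on the other side of $w_2$. So its class is $b\pm2w_2\gamma$, for some $\gamma\in\Pi$. A full disc contains $w_1$, the tether, $b$, $\beta(b)$ and $w_2$. By \eqref{eq:assion},
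$$\beta x\beta^{-1}=x\,X(w_1,\pm w_2\gamma).$$
By Lemma \ref{lem:tether}, $\beta X(w_1,w_2\gamma')\beta^{-1}=X(w_1,\epsilon w_2\delta\gamma')$ for all $\gamma'\in\Pi$. Hence
$$\beta^ex\beta^{-e}=x\,X\big(w_1,\pm w_2(1+\epsilon\delta+\dots+(\epsilon\delta)^{e-1})\gamma\big),$$
and the last factor is trivial in $G$.
\end{proof}

\subsection{Steinberg relations}\label{sect:steinberg}
Let $J\subset I$ be a two-sided ideal which is invariant under the anti-involution, and put $R=A/J$ and $M_R=M\otimes_AR$. We make three assumptions.
\begin{enumerate}
\item The homomorphism $\Pi\to R^\times$ factors through $\pi_1(\Sigma)$.
\item $R=R_+\times R_-$, and the anti-involution interchanges the factors.
\item $\rho$ induces a homomorphism $\bar\rho:G\to\Aut(M_R)/\{\pm1\}$.
\end{enumerate}
Write $1=1_++1_-$ and $M_\pm=M_R1_\pm$. Then $M_+$ is a free $R_+$-module of rank $N=|\cB|$, with basis $e_b=b1_+$, $b\in\cB$.

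\begin{proposition}\label{prop:steinberg}
There is a surjection $\St_N(R_+)\to G$ whose composition with $\bar\rho$ is, up to sign, the standard action on $M_+$.
\end{proposition}

\begin{proof}
The module $M_R$ is the first homology of $S\setminus P$ with coefficients in the local system $R\otimes\varepsilon$. Its monodromy is $-1$ around each point of $P$, and also around $s$, since $n$ is odd. The punctures thus contribute no homology, and the form on $M_R$ is unimodular by Poincar\'e duality. The summands $M_\pm$ are totally isotropic. Let $e_b^*\in M_-$ be the dual basis, so that $\la e_b^*,e_b\ra=1_+$. All elements $X$ are now taken in $G$, and orthogonal complements in $M_R$.

\emph{Step 1.} Let $w\in\{w_{\pm j}\}$ and $b,b'\in\cB_j$, and let $r,r'$ both lie in $R_+$ or both in $R_-$. Then $\la b'r',br\ra=0$. Choose $l\neq j$ such that $D_l$ contains neither $b$ nor $b'$. The element $X(w,b'r')$ is a commutator of $X(w_l,b'r')$ and $X(w,w_{-l})$, and both commute with $X(w,br)$. So the product over the basis defines additive maps $v\mapsto X(w,v)$ on $H_j^\perp\cap M_+$ and on $H_j^\perp\cap M_-$.

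Let $G_j$ be generated by the $X(w_{\pm l},v')$, where $l\neq j$ and $v'\in M_\pm$ is orthogonal to $H_j$ and $H_l$. Let $g\in G_j$ act on $M_R$ by the representative of $\bar\rho(g)$ which fixes $H_j$. Then \eqref{eq:basic} gives
\begin{equation}\label{eq:equivariant}
g\,X(w_{\pm j},v)\,g^{-1}=X(w_{\pm j},gv)\qquad(g\in G_j).
\end{equation}

\emph{Step 2.} Let $v\in M_+$ and $f\in M_-$ be orthogonal to each other and to $H_j$. Put
$$t_j(v,f)=[X(w_j,v),X(w_{-j},f)].$$
This element acts as $E(v,f)$, which on $M_+$ is the transvection $x\mapsto x+v\la f,x\ra$. Assume that $v$ and $f$ are also orthogonal to $H_l$, $l\neq j$. Put
$$\begin{aligned}
x_1&=X(w_l,v),& x_2&=X(w_j,w_{-l}1_+)=X(w_{-l},w_j1_-),\\
x_3&=X(w_{-j},f),& x_4&=X(w_{-l},-f).
\end{aligned}$$
By \eqref{eq:equivariant},
\begin{equation}\label{eq:column}
[x_1,x_2]=X(w_j,v),\qquad x_3x_1x_3^{-1}=x_1,\qquad x_3x_2x_3^{-1}=x_2x_4 .
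\end{equation}
Consequently
$$t_j(v,f)=[x_1,x_2]\,[x_1,x_2x_4]^{-1}=[x_1,x_2]\,x_2\,[x_1,x_4]^{-1}x_2^{-1}[x_1,x_2]^{-1}.$$
The element $[x_1,x_4]=t_l(v,-f)$ lies in $G_j$ and fixes $v$ and $w_{-l}1_+$. So it commutes with $x_2$ and with $[x_1,x_2]$, and we obtain $t_j(v,f)=t_l(v,-f)^{-1}$.

In particular $t_j(v,f)\in G_j$. By \eqref{eq:equivariant} it commutes with $X(w_j,v')$ if $\la f,v'\ra=0$, and with $X(w_{-j},f')$ if $\la f',v\ra=0$. The commutator identities now show that $t_j$ is additive in each variable, as long as all vectors are orthogonal to a second plane $H_l$. It follows that $t_j(v,f)=t_l(v,f)$, and we write $t(v,f)$.

\emph{Step 3.} For $a\neq b$ in $\cB$ and $r\in R_+$ put $x_{ab}(r)=t(e_ar,e_b^*)$. This is additive in $r$. A Steinberg relation involves at most four indices. Among the six discs there are two, $D_j$ and $D_l$, which contain none of them. The generators in the relation then lie in $G_j$, and $g\,t(v,f)\,g^{-1}=t(gv,gf)$ for $g\in G_j$ by \eqref{eq:equivariant}. Thus $x_{ab}(r)$ commutes with $x_{cd}(r')$ if $b\neq c$ and $a\neq d$. For $a\neq c$ we get
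$$x_{ab}(r)\,x_{bc}(r')\,x_{ab}(r)^{-1}=t(e_arr'+e_br',e_c^*)=x_{ac}(rr')\,x_{bc}(r').$$
So we have a homomorphism $\St_N(R_+)\to G$. Let $G'$ be its image.

\emph{Step 4.} By \eqref{eq:column}, $X(w_j,e_br)=t(e_br,w_j1_-)$ for $b\in\cB_j$. The same holds for $w_{-j}$ in place of $w_j$, by \eqref{eq:equivariant}. Since each $w_{\pm j}1_-$ is a dual basis vector up to sign, all $X(w_{\pm j},v)$ with $v\in H_j^\perp\cap M_+$ lie in $G'$.

Now fix $w\in\{w_{\pm1}\}$. The vectors $f\in H_1^\perp\cap M_-$ with $X(w,f)\in G'$ form a group. It is invariant under the $x_{ab}(r)$ with $a,b\in\cB_1$. It contains the dual basis vectors $w_l1_-$ for $l=2,3$, because $X(w,w_l1_-)=X(w_l,w1_+)$. Hence it is all of $H_1^\perp\cap M_-$. By Lemma \ref{lem:generate}, $G'=G$.
\end{proof}

\section{Construction of the projective group}\label{sect:construction}
We now prove Theorem \ref{thm:machine}. Let $\pi$ and $R$ be as in its statement. Since $R\neq0$, no $g_i$ is trivial. Take the pencil $\Sigma_t$ of section \ref{sect:fillings}, and choose $P\subset S$ and $\varepsilon$ as in section \ref{sect:braids}.

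\paragraph{The parameter space}
Let $Z$ be the space of triples $(t,P_t,\varepsilon_t)$. Here $t$ is a regular value of the pencil, $P_t$ is a set of $n$ points in $\Sigma_t\setminus s$, and $\varepsilon_t$ is a sign character which is $-1$ around each of these points. This is a finite \'etale cover of the relative configuration space, so it is smooth and quasi-projective. It is a bundle over the set of regular values. The fibre is connected, because pushing a point along a loop changes $\varepsilon_t$ by the dual class. The fundamental group of the fibre is $B^\varepsilon$.

The homomorphism $\pi\to R^\times$ defines a local system on $Y_{\rm reg}$. Its restrictions to the curves $\Sigma_t$, twisted by $\varepsilon_t$, have first homology $M_R$. The sign local system exists locally over $Z$ and is unique up to $\pm1$. So monodromy defines a homomorphism
$$\bar\rho:\pi_1(Z)\to\Aut(M_R)/\{\pm1\},$$
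which agrees with $\rho$ on $B^\varepsilon$.

Let $c\subset S\setminus P$ be a simple closed curve whose holonomy $h=\varepsilon(c)c\in R^\times$ satisfies $h^e=1$. Then $T_c^e$ acts on $M_R$ as follows:
\begin{equation}\label{eq:PL}
\parbox{0.82\textwidth}{at each crossing with $c$, it adds to a cycle a copy of $c$, whose coefficient is that of the cycle multiplied by $\pm(1+h+\dots+h^{e-1})$.}
\end{equation}

\begin{lemma}\label{lem:finite}
Every boundary loop of $Z$ has finite order under $\bar\rho$.
\end{lemma}

\begin{proof}
Apply stable reduction to the curves $\Sigma_t$ marked by $s$ and $P_t$. It shows that the monodromy of some power of the loop is a product of powers of Dehn twists about disjoint curves. The stable limit maps onto a fibre of the pencil. So each of these curves is contractible in $\Sigma$ or isotopic in $\Sigma$ to a vanishing cycle, and its holonomy has finite order. By \eqref{eq:PL}, a further power acts by an operator $T$ with $(T-1)^2=0$. In characteristic three this gives $T^3=1$.
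\end{proof}

Let $\tilde G$ be the quotient of $\pi_1(Z)$ by all boundary loops in $\ker\bar\rho$. By Lemma \ref{lem:finite} it is a filling of $Z$. Let $G\subset\tilde G$ be the image of $B^0$, which is a normal subgroup.

\paragraph{Relations in $\tilde G$}
A half twist, and the Dehn twist about a disc with five points, are boundary loops: they arise when two or five points collide. So $G$ is a quotient of $\bar B^0$.

Next let $t$ tend to a critical value, while the points tend to distinct smooth points of the singular fibre. We obtain a boundary loop of the relative configuration space with monodromy $T_c^{m_i}$, where $c$ is isotopic to $\delta_i$ in $S$. Conjugating by $B$, we obtain such a loop for every $c\subset S\setminus P$ in this isotopy class, and both signs $\varepsilon(c)$ occur. A power of the loop with monodromy $T_c^e$ lies in $\pi_1(Z)$ if $\varepsilon(c)^e=1$, and it is then a boundary loop of $Z$. By \eqref{eq:PL}, the loops with the following monodromies are trivial in $\tilde G$.
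\begin{enumerate}
\item $T_c^{3}$, if $\delta_i$ is ordinary and $\varepsilon(c)=1$, because $1+1+1=0$.
\item $T_c^{2}$, if $\delta_i$ is ordinary and $\varepsilon(c)=-1$, because $1-1=0$.
\item $T_c^{m_i}$, if $\delta_i$ is special and $\varepsilon(c)=1$, because $\nu(\delta_i)=0$ in $R$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:machine}]
The quotient of $\tilde G$ by the image of $B^\varepsilon$ is generated by the meridians of the critical values. These are trivial there, by 1.\ and 2.\ in the ordinary case and by 3.\ in the special case. So $B^\varepsilon$ maps onto $\tilde G$.

Hence $\tilde G/G$ is abelian. It is a quotient of $B^\varepsilon/B^0$, which has finite index in $H_1(S,\bbZ)$, and the monodromy of the pencil acts trivially on this quotient. Thus a non-zero multiple of each $\delta_i$ dies in $\tilde G/G$. The $\delta_i$ span $H_1(S,\bbQ)$, by Lemma \ref{lem:pencil} and because $\pi$ has finite abelianisation. So $G$ has finite index in $\tilde G$. By Proposition \ref{prop:surface}, the group $\tilde G$ is the fundamental group of a smooth projective surface. The same then holds for $G$.

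Finally, apply Lemma \ref{lem:twist} to the relations 2.\ and 3. It shows that the ideal $I$ of $G$ contains $1-\delta_i$ for ordinary $\delta_i$, and $1+\delta_i+\dots+\delta_i^{m_i-1}$ for special $\delta_i$. By Lemma \ref{lem:pencil}, it contains the kernel $J$ of $A\to R$. The theorem now follows from Proposition \ref{prop:steinberg}.
\end{proof}

\section{Normal subgroups}\label{sect:normal}
Let $R$ be a crossed product as in Theorem \ref{thm:normal}. We shall detect every non-central element of $\St_N(R)$ in a finite simple section.

\paragraph{Finite subgroups}
Let $T\subset\Gamma$ be a finite set containing $1$. Let $W\subset\Omega$ be a non-empty clopen set whose translates $\gamma W$, $\gamma\in T$, are disjoint. Since the action is free, this holds for all sufficiently small $W$ near a given point. Write $e_W$ for the characteristic function of $W$. The elements $u_\gamma e_Wu_{\gamma'}^{-1}$, for $\gamma,\gamma'\in T$, are matrix units. They span a ring $R_{T,W}\cong M_{|T|}(k)$ with unit $e_{TW}$.

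Let $L_{T,W}\subset\St_N(R)$ be generated by the $x_{ab}(r)$ with $r\in R_{T,W}$. It is a quotient of $\St_N(M_{|T|}(k))$. The latter group equals $\SL_{N|T|}(k)$. Indeed, $K_2$ of a ring of stable rank one is stable from $N=3$ on \cite{vdK1,ST}, and $K_2(M_{|T|}(k))=K_2(k)=0$ for a finite field \cite{Milnor}. So $L_{T,W}\cong\SL_{N|T|}(k)$, and it injects into $\GL_N(R)$.

\begin{lemma}\label{lem:local}
Let $g\in\St_N(R)$, let $\omega\in\Omega$, and let $T$ be as above. There are a finite set $T'\supset T$ and a neighbourhood $W_0$ of $\omega$ such that $gL_{T,W}g^{-1}\subset L_{T',W}$, for all non-empty clopen $W\subset W_0$.
\end{lemma}

\begin{proof}
By induction we may assume that $g=x_{cd}(r)$ with $r=fu_\gamma$, $f\in C(\Omega,k)$. Put $T_1=T\cup\gamma^{-1}T$ and $T'=T_1\cup\gamma T_1$. Write $r=r_1+r_2$, where $r_1=re_{T_1W}$. For small $W_0$, the finitely many functions which occur are constant on the relevant translates of $W_0$. Then $r_1\in R_{T',W}$, and $r_2e_{TW}=e_{TW}r_2=0$. The group $L_{T,W}$ is generated by its elements $x_{ab}(r')$ with $(a,b)\neq(d,c)$, and these commute with $x_{cd}(r_2)$. So $g$ acts on $L_{T,W}$ in the same way as $x_{cd}(r_1)\in L_{T',W}$.
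\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:normal}]
Let $\mathcal N$ be a normal subgroup which contains a non-central element $g$. Then $g$ fails to commute with some $x_{ab}(fu_\gamma)$. Apply Lemma \ref{lem:local} with $T=\{1,\gamma\}$ at every point $\omega$. In each case choose a finite set $T''$ strictly larger than $T'$, and shrink $W_0$ so that $L_{T'',W}$ is defined.

By compactness, $x_{ab}(fu_\gamma)$ is a product of elements $x_{ab}(\lambda u_\gamma e_W)\in L_{T,W}$, where $\lambda\in k$ and each $W$ lies in one of the sets $W_0$. One of these factors has a non-trivial commutator with $g$. This commutator lies in $\mathcal N\cap L_{T',W}$, so it is not a scalar matrix in $L_{T'',W}\cong\SL_{N|T''|}(k)$. Therefore $\mathcal N$ contains $L_{T'',W}$.

The elements $r\in R$ with $x_{ab}(r)\in\mathcal N$ for all $a\neq b$ form a two-sided ideal, and we have shown that it contains $e_W$. By minimality, finitely many translates of $W$ cover $\Omega$. So the ideal contains $1$, and $\mathcal N=\St_N(R)$.
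\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}]
Apply Theorem \ref{thm:machine} to the data of Theorem \ref{thm:ring}. We obtain a smooth projective surface whose fundamental group $G$ is a quotient of $\St_N(R_+)$. In particular $G$ is perfect.

If $TW\neq\Omega$, the group $L_{T,W}$ meets the preimage of $\{\pm1\}\subset\GL_N(R_+)$ trivially, and so it injects into $G$. Thus $G$ contains $\SL_m(k)$ for arbitrarily large $m$, and hence every finite group. By Theorem \ref{thm:normal}, every proper normal subgroup of $G$ is central. So $G/Z(G)$ is simple. It is infinite, because it has the groups ${\rm PSL}_m(k)$ as sections.

The ring $R_+$ is finitely generated, so $\St_N(R_+)$ and its quotient $G$ have property (T) by \cite{EJ}. Every non-trivial quotient of $G$ maps onto $G/Z(G)$, and so $G$ has no non-trivial finite quotient. Since finitely generated linear groups are residually finite, all finite-dimensional linear representations of $G$ are trivial.
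\end{proof}

\end{document}
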